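\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]
\newtheorem{prob}{Problem}[section]
\theoremstyle{remark}
\newtheorem{claim}{Claim}[section]
\newtheorem{rem}{Remark}[section]
\renewcommand{\qedsymbol}{$\sharp$}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\cd}{corr.deg}

\begin{document}
\title[Correspondences between smooth hypersurfaces]{Chow forms,\\
correspondences between smooth hypersurfaces\\
and maps of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

A smooth hypersurface of large degree remembers the projective space
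around it. The classical instance is that a birational map between two
smooth hypersurfaces of general type in $\PP^{n+1}$ is the restriction
of a linear isomorphism. This paper describes what happens when the map
is allowed to take several values.

We work over $\CC$. A {\it correspondence of type $(a,b)$} between
irreducible projective $n$-folds $X$ and $Y$ is an irreducible closed
subvariety $T\subset X\times Y$ of dimension $n$ which dominates $X$
with degree $a$ and $Y$ with degree $b$. Lazarsfeld and Martin
(\cite{lm1}) call the least value of $ab$ the {\it correspondence
degree} $\cd(X,Y)$. Its logarithm is a distance on birational
equivalence classes. Extending the results on the degree of
irrationality in \cite{bcd} and \cite{bdelu}, they prove the following.

\begin{thm}[Lazarsfeld--Martin]
If $X,Y\subset\PP^{n+1}$ are very general hypersurfaces of degrees
$d,e\ge 2n+2$, then $\cd(X,Y)=(d-1)(e-1)$.
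\end{thm}

Self-correspondences of a very general hypersurface are treated in
\cite{lm2}. Both papers start from the fact that Hodge theory
prescribes the action of $T$ on holomorphic $n$-forms. For a very
general pair this action is zero, which already forces $a\ge e-n$ and
$b\ge d-n$.

This leaves open the case of {\it arbitrary} smooth hypersurfaces. The
degree of irrationality is at least $d-n$ for all of them
(\cite{bcd}), but to our knowledge no comparable bound has been found
for the correspondence degree. The action on forms is now unknown, and
correspondences of small degree can exist. For example, $X$ may be the
inverse image of $Y$ under an endomorphism of $\PP^{n+1}$. The problem
is therefore to say what they are.

Throughout the paper $n\ge1$, and $X\subset\PP$ and $Y\subset\PP'$ are
smooth hypersurfaces of degrees $d$ and $e$ in two copies of
$\PP^{n+1}$. We call a correspondence $T$ between $X$ and $Y$
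{\it ambient} if there is a correspondence $Z$ between $\PP$ and
$\PP'$, of the same type as $T$ and finite over both factors, such that
$$Z\cap(X\times\PP')=T=Z\cap(\PP\times Y)$$
as sets. The main result is

\begin{thm}\label{thm:A}
Let $T$ be a correspondence of type $(a,b)$ between $X$ and $Y$. If
$$e\ge 7a+n\qquad\text{and}\qquad d\ge 7b+n,$$
then $T$ is ambient, and its extension $Z$ is unique. In particular
$a\,d^{n+1}=b\,e^{n+1}$.
\end{thm}

Whenever $d,e\ge 2$ are distinct, there are non-ambient correspondences
with $a<e$ and $b<d$. Thus the range is optimal up to a constant
factor. There is also a version involving only the product $ab$. For
$d\ge e>n$ set
$$\beta=\frac{(e-n)^2}{14n+49}\Big(\frac{e-n}{d-n}\Big)^{n-1}.$$

\begin{thm}\label{thm:B}
If $d\ge e>n$, then every correspondence of type $(a,b)$ between $X$
and $Y$ with $ab\le\beta$ is ambient. Consequently, if $d/e=r/s$ in
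lowest terms, then
$$\min\{(rs)^{n+1},\beta\}\le\cd(X,Y)\le(d-1)(e-1).$$
\end{thm}

For instance, fix $n$ and let $d,e$ be coprime with bounded ratio. Then
$\cd(X,Y)$ has order of magnitude $de$ for {\it every} smooth pair, as
it does for a very general one. The other term in the minimum is also
needed: it is the exact correspondence degree of the Fermat
hypersurfaces of degrees $rg$ and $sg$ when $g\gg0$.

The proof runs as follows. The fibres of $T$ over $X$ are encoded in the
Chow form
$$P_0(x,\xi)=\prod_{y\in T_x}\langle y,\xi\rangle ,$$
whose coefficients are sections of a line bundle $L$ on $X$. The trace
on $n$-forms bounds the degree of $L$, and Bogomolov's inequality then
lifts $P_0$ to a polynomial $P(x,\xi)$ of degree less than $d/3$ in
$x$. Splitting into linear factors can be expressed by identities which
are only {\it cubic} in $P$. These identities have degree less than $d$
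and hold on $X$, so they hold on $\PP$. This produces $Z$. Finally we
compare the base loci of the two Chow forms of $Z$, using the
smoothness of $X$ and $Y$, to show that $Z$ is finite.

\bigskip

A second question concerns rational maps from $X$ onto other varieties.
Serrano (\cite{se}), Reider (\cite{re}) and Paoletti (\cite{pa2}) give
numerical conditions under which a map from a divisor to $\PP^1$
extends to the ambient variety. For other targets, see \cite{llz} for
very general $X$. Theorem \ref{thm:A} gives an extension theorem with
no hypothesis on the target and no generality hypothesis on $X$.

\begin{thm}\label{thm:C}
Let $f:X\dashrightarrow B$ be a dominant rational map of finite degree
$k\ge2$, and suppose that $d\ge 7(k-1)+n$. Then there is a finite
morphism $\phi:\PP\to S$ of degree $k$ onto a normal variety such that
$X=\phi^{-1}(\phi(X))$, and $f$ is the composition of $\phi|_X$ with a
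birational map $\phi(X)\dashrightarrow B$.
\end{thm}

When the target is itself a hypersurface, more is known. Sheppard
(\cite{sh}) showed that for $n\ge3$ a nonconstant {\it morphism} from a
hypersurface to a smooth hypersurface of general type is a pull-back by
an endomorphism of $\PP^{n+1}$. His proof begins with the Lefschetz
theorem on Picard groups. Harui, Komeda and Ohbuchi (\cite{hko})
classified the double coverings between smooth plane curves. We obtain:

\begin{cor}\label{cor:maps}
Let $f:X\dashrightarrow Y$ be a dominant rational map of degree $k$,
with $e\ge n+7$ and $d\ge 7k+n$. Then $f$ extends to a finite morphism
$\phi:\PP\to\PP'$ with $\phi^*Y=X$. In particular $e$ divides $d$, and
$k=(d/e)^{n+1}$.
\end{cor}

\begin{cor}\label{cor:curves}
The same conclusion holds for every covering $X\to Y$ of degree $k$
between smooth plane curves with $e\ge 7\sqrt k+2$.
\end{cor}

\section{\bf Preliminaries}

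We write $p$ and $q$ for the projections to $\PP$ and $\PP'$, and $H$
and $H'$ for the two hyperplane classes and their pull-backs.
Homogeneous coordinates on $\PP$ and $\PP'$ are $x$ and $y$, and the
dual coordinates are $\eta$ and $\xi$. The restriction
$H^0(\PP,\OO(t))\to H^0(X,\OO(t))$ is onto for every $t$, and bijective
for $t<d$.

Three standard results will be used.

\begin{thm}[Bogomolov; \cite{bo}, {\cite[Theorem 7.3.1]{hl}}]
\label{thm:bog}
A slope semistable torsion free sheaf $\mathcal F$ of rank two on $\PP$
satisfies
$$(4c_2(\mathcal F)-c_1(\mathcal F)^2)\cdot H^{n-1}\ge0.$$
\end{thm}

\begin{thm}[Khovanskii--Teissier; {\cite[Theorem 1.6.1]{la2}}]
\label{thm:kt}
If $A_1$ and $A_2$ are nef divisors on an irreducible projective
variety of dimension $m$, then
$$(A_1\cdot A_2^{m-1})^m\ge (A_1^m)(A_2^m)^{m-1}.$$
\end{thm}

\begin{lem}[Negativity lemma; {\cite[Lemma 3.39]{km}}]\label{lem:neg}
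Let $h$ be a birational morphism of normal projective varieties, and
$\Delta$ a Cartier divisor on its source. If $h_*\Delta=0$ and
$-\Delta$ is $h$-nef, then $\Delta$ is effective.
\end{lem}

For plane curves the next lemma is a form of Max Noether's theorem (see
\cite{ha}). The method of proof is due to Lazarsfeld and Reider
(\cite{la1}, \cite{re}), and was carried over to higher dimension by
Paoletti (\cite[\S2]{pa1}, \cite{pa2}).

\begin{lem}\label{lem:noether}
Let $L$ be a line bundle on $X$ with two sections $s_0,s_1$ that do not
vanish on a common divisor. Suppose that $\delta=L\cdot H^{n-1}<d^2/4$.
Then there is an integer $j$ such that
$$0\le j<d/2,\qquad j(d-j)\le\delta,\qquad
H^0(X,\OO(j)\otimes L^{-1})\ne0 .$$
\end{lem}

\begin{proof}
Let $\mathcal F$ be the kernel of $(s_0,s_1):\OO_\PP^2\to L$. It is a
reflexive sheaf of rank two. A general plane $\Pi$ meets $X$ in a
smooth curve $C$ on which $s_0,s_1$ have no common zero, and
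$$0\longrightarrow\mathcal F|_\Pi\longrightarrow\OO_\Pi^2
\longrightarrow L|_C\longrightarrow0$$
is exact. Hence $c_1(\mathcal F)=-d$ and $c_2(\mathcal F)=\delta$.

By Theorem \ref{thm:bog}, $\mathcal F$ is not semistable. A saturated
destabilizing subsheaf is reflexive of rank one, so it is $\OO(-j)$
with $j<d/2$. We have $j\ge0$ because $\mathcal F\subset\OO^2$. The
quotient is $\mathcal I(j-d)$, where $\mathcal I$ defines a subscheme
of codimension at least two. Computing $c_2$ gives $j(d-j)\le\delta$.

The inclusion $\OO(-j)\subset\OO^2$ is given by forms $g_0,g_1$ of
degree $j$ with $g_0s_0+g_1s_1=0$ on $X$. They do not both vanish on
$X$, since $j<d$. So $(g_0,g_1)|_X=\sigma\cdot(-s_1,s_0)$ for a nonzero
rational section $\sigma$ of $\OO(j)\otimes L^{-1}$. By the hypothesis
on $s_0$ and $s_1$, this section has no poles.
\end{proof}

We also need the classical fact that a reduced hypersurface with
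vanishing second fundamental form is a union of hyperplanes. For a form
$P(\xi)$ and vectors $u,v\in\CC^{n+2}$, let subscripts denote
directional derivatives, and put
$$\Phi_{u,v}(P)=P_u^2P_{vv}-2P_uP_vP_{uv}+P_v^2P_{uu}.$$

\begin{lem}\label{lem:split}
Let $K\supset\CC$ be a field and $P\in K[\xi]$ a squarefree form of
positive degree. Then $P$ is a product of linear forms over
$\overline K$ if and only if $P$ divides $\Phi_{u,v}(P)$ for all
$u,v\in\CC^{n+2}$.
\end{lem}

\begin{proof}
We may take $K=\overline K$. Since $P$ is squarefree, the divisibility
means that $\Phi_{u,v}(P)$ vanishes at each smooth point $\xi$ of the
cone $P=0$. By Zariski density we may let $u,v$ range over $K^{n+2}$.
Now
$$\Phi_{u,v}(P)(\xi)=d^2P_\xi(w,w),\qquad w=P_u(\xi)v-P_v(\xi)u,$$
and these vectors $w$ fill the tangent space at $\xi$. So the condition
is that $d^2P_\xi$ vanish on the tangent space.

This holds at the smooth points of a linear component: if $P=\ell R$
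and $\ell(\xi)=\ell(w)=0$, then $d^2P_\xi(w,w)=0$. Conversely, suppose
that it holds at all smooth points. Then $d^2P_\xi(w,\cdot)$ is a
multiple of $dP_\xi$ for every tangent vector $w$, so the Gauss map
$\xi\mapsto[dP_\xi]$ has zero differential. It is therefore equal to a
constant $[\ell]$ on each component, and by Euler's formula that
component is the hyperplane $\ell=0$.
\end{proof}

\section{\bf Chow Forms of Correspondences}

Let $U$ be either $X$ or $\PP$. Let $\Gamma\subset U\times\PP'$ be an
irreducible closed subvariety, generically finite of degree $a\ge1$
over $U$. Its generic fibre is a closed point of degree $a$ of $\PP'$
over the field $\CC(U)$. The product of the linear forms
$\langle y,\xi\rangle$ attached to its $a$ conjugates is therefore, up
to a scalar, an irreducible element of $\CC(U)[\xi]$.

\begin{defn}
Removing the poles and the common divisorial zeros of the coefficients
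of this product, we obtain a line bundle $L$ on $U$ and an element
$$P\in H^0(U,L)\otimes\CC[\xi]_a,$$
the {\it Chow form} of $\Gamma$ over $U$. The common zero set $\Bs(P)$
of its coefficients has codimension at least two.
\end{defn}

By resolving a Galois closure of $\Gamma\to U$ we find a smooth
projective variety $W$, a generically finite surjection $\pi:W\to U$
and morphisms $y_1,\dots,y_a:W\to\PP'$ which list the points of the
general fibre. We call these data a {\it splitting} of $\Gamma$ over
$U$. Each $(\pi,y_i)$ maps $W$ onto $\Gamma$ with degree $\deg(\pi)/a$.
We put $H_i=y_i^*H'$.

\begin{lem}\label{lem:chow}
{\rm (i)} For $x\notin\Bs(P)$ the form $P(x,\xi)$ is a product of linear
forms $\langle y,\xi\rangle$, and the points $y$ that occur are exactly
those of the fibre $\Gamma_x$.

{\rm (ii)} $L\cdot H^{\dim U-1}=\Gamma\cdot H'\cdot H^{\dim U-1}$.

{\rm (iii)} If $\Gamma$ is finite over $U$, then $\Bs(P)=\emptyset$.
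\end{lem}

\begin{proof}
On $W$ we have $\pi^*P=\sigma\prod\langle y_i,\xi\rangle$, where
$\sigma$ is a rational section of $\pi^*L-\sum H_i$. The product is a
nonzero form at every point of $W$. Hence $\sigma$ is regular, with
zero set $\pi^{-1}\Bs(P)$. This gives (i), and (ii) follows by the
projection formula.

In case (iii) we may use in place of $W$ the normalization of $U$ in
the Galois closure, because the $y_i$ are already morphisms there. Then
$\pi$ is finite, so the zero set of $\sigma$ has codimension at least
two and must be empty.
\end{proof}

Let $\Ch_a(Y)\subset\PP(\CC[\xi]_a)$ be the set of products
$\prod_{i=1}^a\langle y_i,\xi\rangle$ with all $y_i\in Y$. It is
closed, being the image of $Y^a$.

From now on $T$ is a correspondence of type $(a,b)$ between $X$ and
$Y$, and
$$d_0=d-n,\qquad e_0=e-n,\qquad\delta=T\cdot H'\cdot H^{n-1}.$$
Note that $T\cdot H^n=ad$ and $T\cdot H'^n=be$.

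The trace of $T$ on $n$-forms is nonzero when canonical forms separate
the points of a general fibre (\cite{bcd}, \cite[\S1]{lm1}). Keeping
track of degrees in that argument gives an upper bound for $\delta$.

\begin{prop}\label{prop:degree}
If $2a<e_0$, then
$$\delta\le\frac{a\,d\,(d_0-2)}{e_0-2a}.$$
\end{prop}

\begin{proof}
Take a splitting $W$ of $T$ over $X$, and put $m=e_0-2$, so that
$K_Y=\OO_Y(m)$. The Jacobian of $y_i:W\to Y$ is a nonzero section $c_i$
of $K_W-mH_i$. For $\omega\in H^0(Y,K_Y)$, the sum $\sum y_i^*\omega$
is the pull-back of a holomorphic form on $X$, namely the trace of
$q^*\omega$ from a resolution of $T$. Hence the $\OO_W$-linear map
$$\theta:\CC[y]_m\otimes\OO_W\longrightarrow K_W,\qquad
g\longmapsto\sum_i c_i\,g(y_i),$$
takes its values in the subsheaf $\pi^*K_X$.

Choose linear forms $\ell,\ell'$ such that the rational functions
$\ell(y_i)/\ell'(y_i)$ on $W$ are distinct, and set
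$$\lambda_i=\ell(y_i)\,\ell'-\ell'(y_i)\,\ell .$$
This is a linear form in $y$ with coefficients in $H^0(W,H_i)$. We have
$\lambda_i(y_i)=0$, and $\lambda_i(y_1)\ne0$ for $i\ge2$. By hypothesis
$m-a+1\ge0$. For every $g\in\CC[y]_{m-a+1}$,
$$\theta(g\lambda_2\cdots\lambda_a)=g(y_1)\,c,\qquad
c=c_1\lambda_2(y_1)\cdots\lambda_a(y_1)\neq0,$$
is a regular section of $\pi^*K_X+H_2+\dots+H_a$. The sections $g(y_1)$
have no common zero. So $c$ is a regular section of
$$\pi^*K_X+H_2+\dots+H_a-(m-a+1)H_1 .$$
Intersect this class with $\pi^*H^{n-1}$. Since
$H_i\cdot\pi^*H^{n-1}=\deg(\pi)\,\delta/a$ for every $i$, we obtain
$d(d_0-2)\ge(m-2a+2)\,\delta/a$.
\end{proof}

\begin{cor}\label{cor:ab}
If $2a<e_0$, then
$$a\ge b\cdot\frac ed\Big(\frac{e_0-2a}{d_0}\Big)^n .$$
\end{cor}

\begin{proof}
Theorem \ref{thm:kt} on $T$ gives $be\le ad\,(\delta/ad)^n$. Now apply
the proposition.
\end{proof}

We can now extend $T$ over the first factor.

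\begin{prop}\label{prop:lift}
Suppose that $7a\le e_0$. Then there is an irreducible closed
subvariety $Z\subset\PP\times\PP'$, generically finite of degree $a$
over $\PP$, with the following properties.

{\rm (i)} $Z_x=T_x$ for general $x\in X$. In particular $T\subset Z$.

{\rm (ii)} The Chow form $P$ of $Z$ satisfies
$P(x,\xi)\in\Ch_a(Y)$ for all $x\in X\setminus\Bs(P)$.

{\rm (iii)} The degree $j=Z\cdot H'\cdot H^n$ of $P$ in $x$ satisfies
$$j<\frac{2a\,d_0}{e_0}\le\frac27\,d_0 .$$
\end{prop}

\begin{proof}
Let $P_0\in H^0(X,L)\otimes\CC[\xi]_a$ be the Chow form of $T$ over
$X$. By Lemma \ref{lem:chow}, $L\cdot H^{n-1}=\delta$. Since
$e_0-2a\ge\frac57e_0$, Proposition \ref{prop:degree} gives
$$\delta<\frac{7a\,d\,d_0}{5e_0}<\frac{d^2}5 .$$
Apply Lemma \ref{lem:noether} to two general linear combinations of the
coefficients of $P_0$. We get $j<d/2$ with $j(d-j)\le\delta$, and a
nonzero section $\sigma$ of $\OO(j)\otimes L^{-1}$. The inequality
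$j(d-j)<d^2/5$ forces $j<\frac3{10}d$. Hence
$$j\le\frac{10\,\delta}{7d}<\frac{2a\,d_0}{e_0}.$$

Lift $\sigma P_0$ to a form $P(x,\xi)$ of bidegree $(j,a)$, and divide
it by the greatest common divisor of its coefficients. This can only
lower $j$. We still have $P|_X=\sigma P_0$ for a new nonzero $\sigma$,
which is regular because the coefficients of $P_0$ have no common
divisorial zero. The form $P$ is irreducible over $\CC(\PP)$. Indeed, by
Gauss's lemma a factorization could be taken in $\CC[x,\xi]$, and it
would restrict to a factorization of $P_0$ over $\CC(X)$.

\begin{claim}
$P$ is a product of linear forms over the algebraic closure of
$\CC(\PP)$.
\end{claim}

\begin{proof}
Fix $u,v\in\CC^{n+2}$. By Lemma \ref{lem:split},
$\Phi_{u,v}(P_0)=P_0Q_0$, where the coefficients of $Q_0$ are rational
sections of $L^2$. Gauss's lemma, applied in the local ring of each
prime divisor of $X$, shows that they are regular. So $\sigma^2Q_0$
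lifts to a form $Q(x,\xi)$ of degree $2j$ in $x$. The difference
$$\Phi_{u,v}(P)-PQ$$
restricts on $X$ to $\sigma^3(\Phi_{u,v}(P_0)-P_0Q_0)=0$. Its degree in
$x$ is $3j<d$, so it vanishes identically. Lemma \ref{lem:split} now
applies to $P$.
\end{proof}

The linear factors of $P$ form a single Galois orbit, so they define a
closed point of degree $a$ of $\PP'$ over $\CC(\PP)$. Let $Z$ be its
closure in $\PP\times\PP'$. Then $P$ is the Chow form of $Z$.
Properties (i) and (iii) follow from Lemma \ref{lem:chow}. Property
(ii) holds for general $x\in X$, hence for all
$x\in X\setminus\Bs(P)$, because $\Ch_a(Y)$ is closed.
\end{proof}

\section{\bf Extension of correspondences and the correspondence
degree}

Suppose first that $T$ is ambient, with extension $Z$. As $T$ and $Z$
have the same type, the projection formula shows that the divisors
$p^*X$ and $q^*Y$ on $Z$ both have associated cycle $T$. Thus $dH$ and
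$eH'$ are numerically equivalent on $Z$, and
\begin{equation}\label{eq:num}
a\,d^{n+1}=b\,e^{n+1},\qquad Z\cdot H'\cdot H^n=\frac{ad}e .
\end{equation}
Theorem \ref{thm:A} therefore amounts to the following statement.

\begin{thm}\label{thm:main}
If $7a\le e_0$ and $7b\le d_0$, then $T$ is ambient and its extension
is unique.
\end{thm}

\begin{proof}
Let $Z$, $P$ and $j$ be given by Proposition \ref{prop:lift}.
Exchanging $X$ and $Y$, we also get a subvariety $Z'\supset T$ of degree
$b$ over $\PP'$. Let $P'(y,\eta)$ be its Chow form over $\PP'$, of
bidegree $(j',b)$. We have
\begin{equation}\label{eq:jj}
j<\frac{2a\,d_0}{e_0},\qquad j'<\frac27\,e_0 .
\end{equation}

\begin{claim}\label{cl:equal}
Let $Z_1\subset\PP\times\PP'$ be an irreducible closed subvariety of
dimension $n+1$ containing $T$, with $Z_1\cdot H^{n+1}=a$ and
$Z_1\cdot H'\cdot H^n=j$. Then $Z_1=Z'$. In particular $Z=Z'$.
\end{claim}

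\begin{proof}
As $A$ ranges over the skew-symmetric matrices, the vectors $Ax$ fill
the hyperplane $\langle x,\eta\rangle=0$. So by Lemma \ref{lem:chow} the
forms $P'(y,Ax)$ cut out $Z'$ set-theoretically away from
$q^{-1}\Bs(P')$. They have degree $b$ in $x$ and $j'$ in $y$, and they
vanish on $T$. If one of them did not vanish on $Z_1$, its divisor on
$Z_1$ would contain $T$. By \eqref{eq:jj} this would give
$$ad=T\cdot H^n\le Z_1\cdot(bH+j'H')\cdot H^n=ab+jj'
<\frac17\,ad_0+\frac47\,ad_0,$$
which is false. Hence all these forms vanish on $Z_1$. Moreover
$q(Z_1)$ contains $Y$, so it does not lie in $\Bs(P')$. Thus
$Z_1\subset Z'$, and the two have the same dimension.
\end{proof}

It remains to show that $Z$ is finite over both factors. Choose a
resolution $\widetilde Z\to Z$ on which the ideals generated by the
coefficients of $P$ and of $P'$ become invertible. We keep the letters
$p,q$ for the projections of $\widetilde Z$.

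By Proposition \ref{prop:lift}(i), a prime divisor of $\widetilde Z$
which dominates $X$ maps onto $T$, and so has degree at least $a$ over
$X$. Since $p_*p^*X=aX$, there is exactly one such divisor
$\widetilde T$, and it has multiplicity one in $p^*X$. The same
argument applies to $Y$, and gives the same divisor. Therefore
$$p^*X=\widetilde T+V,\qquad q^*Y=\widetilde T+V',$$
where $V$ and $V'$ are effective, $p_*V=0$ and $q_*V'=0$. Put
$$\nu=V'\cdot H^n=ej-ad,\qquad \nu'=V\cdot H'^n=dj'-be .$$
These numbers are nonnegative. We shall prove that they vanish.

Let $\Lambda$ be the effective divisor on $\widetilde Z$ defined by the
coefficients of $P'$. The form $P'$ induces a morphism
$$\psi:\widetilde Z\longrightarrow\PP(\CC[\eta]_b),\qquad
\psi^*\OO(1)=M=j'H'-\Lambda .$$
The form $\psi(z)$ is divisible by $\langle p(z),\eta\rangle$ for
general $z$, and hence for every $z\in\widetilde Z$.

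\begin{claim}\label{cl:arc}
$V'\cdot H^n\le\Lambda\cdot H^n$.
\end{claim}

\begin{proof}
Let $R$ be a component of $V'$ with $R\cdot H^n>0$. Let $c\ge1$ and
$l\ge0$ be its multiplicities in $V'$ and $\Lambda$. It suffices to
show that $c\le l$.

The image $p(R)$ is a divisor, and it is not $X$ because
$R\ne\widetilde T$. Take a general point $z\in R$, so that
$p(z)\notin X$, and a holomorphic arc through $z$ transversal to $R$.
Lift its image in $\PP'$ to an arc $y(t)$ in $\CC^{n+2}\setminus\{0\}$.
If $G$ is the equation of $Y$, then
$$G(y(t))=O(t^c),\qquad P'(y(t),\eta)=t^l\,(\Psi(\eta)+O(t)),$$
where the nonzero form $\Psi$ represents $\psi(z)$.

Since $Y$ is smooth, the implicit function theorem gives an arc
$\bar y(t)=y(t)+O(t^c)$ with $G(\bar y(t))=0$. Suppose that $c>l$. Then
also
$$P'(\bar y(t),\eta)=t^l\,(\Psi(\eta)+O(t)).$$
For small $t\ne0$ the point $\bar y(t)$ lies in $Y\setminus\Bs(P')$, so
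the left side lies in $\Ch_b(X)$ by Proposition \ref{prop:lift}(ii).
Letting $t\to0$, we find that $\Psi\in\Ch_b(X)$. But $\Psi$ has the
factor $\langle p(z),\eta\rangle$ with $p(z)\notin X$, a contradiction.
\end{proof}

\begin{claim}\label{cl:kt}
$M\cdot H^n\ge ab$.
\end{claim}

\begin{proof}
Take a splitting $\pi:W\to\PP'$, $x_1,\dots,x_b:W\to\PP$ of $Z$ over
$\PP'$. After blowing up $W$, we may assume that $(x_1,\pi)$ factors
through $\widetilde Z$. The composition of this map with $\psi$ is
given by $\prod\langle x_i,\eta\rangle$, so $M$ pulls back to
$\sum x_i^*H$.

All the maps $(x_i,\pi):W\to Z$ have the same degree $w$. Hence
$(x_i^*H)^{n+1}=wa$ for every $i$. By Theorem \ref{thm:kt},
$$w\,M\cdot H^n=\sum_{i=1}^b x_i^*H\cdot(x_1^*H)^n\ge b\,wa .$$
\end{proof}

Since $\Lambda\cdot H^n=jj'-M\cdot H^n$, the last two claims give
$\nu\le jj'-ab$. By symmetry $\nu'\le jj'-ab$. On the other hand, the
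definitions of $\nu$ and $\nu'$ give the identity
$$e\,(jj'-ab)=j'\nu+a\nu' .$$
Therefore
$$e\max\{\nu,\nu'\}\le(j'+a)\max\{\nu,\nu'\}.$$
By \eqref{eq:jj} we have $j'+a<\frac37e_0<e$. So $\nu=\nu'=0$.

It follows that every component of
$$\Delta=p^*X-q^*Y=V-V'$$
is contracted by both $p$ and $q$. The class of $\Delta$ is $dH-eH'$,
so $-\Delta$ is $p$-nef and $\Delta$ is $q$-nef. Apply Lemma
\ref{lem:neg} to the birational parts of the Stein factorizations of
$p$ and $q$. We find that $\Delta$ and $-\Delta$ are both effective, so
$\Delta=0$.

Thus $dH$ and $eH'$ have the same degree on every curve of
$\widetilde Z$, and hence on every curve of $Z$. No curve of $Z$ is
contracted by both projections, so none is contracted by either. Hence
$Z$ is finite over $\PP$ and over $\PP'$. Every component of
$Z\cap(X\times\PP')$ has dimension $n$ and so dominates $X$. By
Proposition \ref{prop:lift}(i) this intersection is $T$. In the same
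way $Z\cap(\PP\times Y)=T$. So $T$ is ambient.

Finally, $\nu=0$ means that $j=ad/e$. By \eqref{eq:num}, any other
extension of $T$ satisfies the hypotheses of Claim \ref{cl:equal}, and
is equal to $Z$.
\end{proof}

\begin{exmp}\label{ex:proj}
Let $d,e\ge2$. Projection from a point of $X$ and from a point of $Y$
gives rational maps to $\PP^n$ of degrees $d-1$ and $e-1$. A dominant
component $T$ of their fibre product has
$$a\le e-1,\qquad b\le d-1,\qquad a(d-1)=b(e-1).$$
The function $t^{n+1}/(t-1)$ is strictly increasing for $t\ge2$. So if
$d\ne e$, then \eqref{eq:num} fails and $T$ is not ambient. Hence the
constant $7$ in Theorem \ref{thm:A} cannot be replaced by a constant
smaller than $1$.
\end{exmp}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $\rho=e_0/d_0$. Then $\rho\le e/d\le1$, and
$$\beta=\frac{\rho^n\,d_0e_0}{7(2n+7)} .$$
Suppose that $T$ is not ambient. By Theorem \ref{thm:main} there are
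three cases.

If $7a>e_0$ and $7b>d_0$, then $ab>d_0e_0/49>\beta$.

If $7a\le e_0$ and $7b>d_0$, then Corollary \ref{cor:ab} and
Bernoulli's inequality give
$$a\ge b\,\rho^{n+1}\Big(1-\frac{2a}{e_0}\Big)^n
>\frac{\rho^n}7\,(e_0-2na).$$
Hence $a>\rho^ne_0/(2n+7)$, and $ab>\beta$.

If $7a>e_0$ and $7b\le d_0$, we use Corollary \ref{cor:ab} with $X$ and
$Y$ exchanged:
$$b\ge\frac a\rho\Big(1-\frac{2b}{d_0}\Big)^n>\frac17\,(d_0-2nb).$$
Hence $b>d_0/(2n+7)$, and again $ab>\beta$.

This proves the first assertion. If $T$ is ambient, then
$a\,r^{n+1}=b\,s^{n+1}$ by \eqref{eq:num}. So $s^{n+1}$ divides $a$ and
$r^{n+1}$ divides $b$, which gives the lower bound for $\cd(X,Y)$. The
upper bound comes from Example \ref{ex:proj}.
\end{proof}

\begin{exmp}
Any two smooth plane curves of coprime degrees $d>e\ge2$ have
correspondence degree greater than $(e-1)^2/63$.
\end{exmp}

\begin{exmp}
Fix coprime integers $r\ge s\ge 1$, and let $X$ and $Y$ be the Fermat
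hypersurfaces of degrees $rg$ and $sg$. They cover the Fermat
hypersurface of degree $g$ with degrees $r^{n+1}$ and $s^{n+1}$. So
$\cd(X,Y)\le(rs)^{n+1}$. As $\beta\to\infty$ with $g$, Theorem
\ref{thm:B} shows that equality holds for $g\gg0$.
\end{exmp}

\section{\bf Rational maps of low degree}

We turn to the second question of the Introduction.

\begin{prob}
Describe the subfields of small index in the function field of an
arbitrary smooth hypersurface.
\end{prob}

Such a subfield defines an equivalence relation on an open subset of
$X$. Each component of this relation extends by Theorem
\ref{thm:main}. What has to be checked is that the extensions again
form an equivalence relation.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Here $Y=X$ and $\PP'=\PP$. Choose dense open sets $X_0\subset X$ and
$B_0\subset B$ such that $f:X_0\to B_0$ is finite and \'etale. Let
$T_1,\dots,T_h$ be the closures of the components of
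$X_0\times_{B_0}X_0$, with $T_1$ the diagonal. Then $T_i$ is a
correspondence of some type $(a_i,a_i)$, and $\sum a_i=k$. In
particular $a_i\le k-1$ for all $i$.

By Theorem \ref{thm:main} each $T_i$ has an extension $Z_i$. These are
distinct, and by uniqueness $Z_1$ is the diagonal of $\PP\times\PP$. By
\eqref{eq:num} and Lemma \ref{lem:chow}, the Chow form $P_i$ of $Z_i$
has bidegree $(a_i,a_i)$ and no base points. So
$$P=P_1\cdots P_h=\sum_\alpha c_\alpha(x)\,\xi^\alpha$$
has bidegree $(k,k)$, and defines a morphism
$\phi_0:\PP\to\PP(\CC[\xi]_k)$.

\begin{claim}
$\phi_0(x)=\phi_0(y)$ if and only if $(x,y)\in Z_1\cup\dots\cup Z_h$.
\end{claim}

\begin{proof}
The form $P(y,\xi)$ has the factor $\langle y,\xi\rangle$. If
$\phi_0(x)=\phi_0(y)$, this factor divides some $P_i(x,\xi)$, and so
$(x,y)\in Z_i$.

For the converse, note that for general $x\in X$ the factors of
$P(x,\xi)$ correspond to the $k$ points of $f^{-1}(f(x))$. Hence the
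forms
$$c_\alpha(x)c_\gamma(y)-c_\gamma(x)c_\alpha(y),$$
of bidegree $(k,k)$, vanish on every $T_i$. If one of them did not
vanish on $Z_i$, we would have
$$a_id=T_i\cdot H^n\le Z_i\cdot(kH+kH')\cdot H^n=2ka_i .$$
This is impossible, because $d\ge7k-6>2k$.
\end{proof}

By the claim, $\phi_0$ is finite of degree $k$ onto its image. Let $S$
be the normalization of the image, and $\phi:\PP\to S$ the induced
morphism. The equality $\phi\circ p=\phi\circ q$ holds on a dense open
subset of each $Z_i$, hence on all of $Z_i$. So $\phi$ and $\phi_0$
have the same fibres.

Since $Z_i\cap(X\times\PP)=T_i\subset X\times X$, we get
$X=\phi^{-1}(\phi(X))$. Finally, $\phi|_X$ and $f$ have the same
general fibres, so they define the same subfield of $\CC(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maps}]
The graph of $f$ has type $(1,k)$, so it is ambient by Theorem
\ref{thm:main}. Its extension $Z$ is finite and birational over $\PP$.
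Hence $Z$ is the graph of a finite morphism $\phi:\PP\to\PP'$ of degree
$k$. The divisors $p^*X$ and $q^*Y$ agree on $Z$, so $\phi^*Y=X$. Thus
$\phi$ is given by forms of degree $d/e$, and $k=(d/e)^{n+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
We have $e\ge9$, and the Riemann--Hurwitz formula gives
$$d(d-3)\ge k\,e(e-3)\ge k(e-2)^2\ge49k^2 .$$
So $d\ge7k+1$, and Corollary \ref{cor:maps} applies.
\end{proof}

\begin{exmp}
Let $e\ge4$ and $d=e^2-3e+3$. Let $X$ be the Fermat curve of degree
$d$, and $Y$ the smooth curve
$y_0^{e-1}y_1+y_1^{e-1}y_2+y_2^{e-1}y_0=0$. The classical substitution
$$y=(x_0^{e-1}x_2:\ x_1^{e-1}x_0:\ x_2^{e-1}x_1)$$
turns the equation of $Y$ into
$(x_0x_1x_2)^{e-1}(x_0^d+x_1^d+x_2^d)$. It has no base point on $X$, so
it defines a covering $X\to Y$ of degree $k=d$. This number lies
strictly between $(e-2)^2$ and $(e-1)^2$, so it is not a square. Hence
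Corollary \ref{cor:curves} can fail when $e>\sqrt k+1$. For $e\ge8$ the
example also shows that the first inequality of Theorem \ref{thm:A}
does not suffice by itself.
\end{exmp}

\begin{rem}
We do not know the best constant in Theorem \ref{thm:A}, which lies
between $1$ and $7$. Also, the bound $\beta$ weakens when $n\ge2$ and
$d$ is much larger than $e$. It would be interesting to decide whether
it can be replaced by $c_n(e-n)^2$, with $c_n>0$ depending only on $n$.
\end{rem}

\end{document}
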